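# Label-setting below an obstacle: deterministic MDPs, discounted shortest paths and two-variable systems in Õ(mn) time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give deterministic strongly polynomial Õ(mn)-time algorithms for deterministic Markov decision processes and for discounted all-pairs shortest paths, both with arbitrary edge-dependent discount factors. The second result answers open questions of Madani, Thorup and Zwick and of Karczmarz. Both rest on an idea of Andrews and Vladimirsky: a discounted problem can be solved by Dijkstra's method when its value stays below a suitable obstacle. By a separate randomized argument, we obtain the same time bound for feasibility of linear systems with two variables per inequality.

## 1. Introduction

Let $G=(V,E)$ be a directed multigraph with $n\ge2$ vertices and $m\ge n$ edges. An edge $e=ab$ from $a$ to $b$ carries a map $f_e(\theta)=c_e+\gamma_e\theta$ with $\gamma_e>0$. A vector $x$ *satisfies* $e$ if $x_a\le f_e(x_b)$, and *violates* it otherwise. For a walk $P=e_1\cdots e_k$, put $f_P=f_{e_1}\circ\dots\circ f_{e_k}$ and let $\gamma(P)$ be its slope. We study three problems.

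- **Deterministic Markov decision process (DMDP).** All $\gamma_e<1$, and every vertex has an outgoing edge. Find the unique $v$ with $v_a=\min_{e=ab}f_e(v_b)$ for all $a$. The minimizing edges give an optimal policy.
- **Discounted all-pairs shortest paths (DAPSP).** All $\gamma_e<1$. For all $a,\tau\in V$, find $d(a,\tau)=\inf f_P(0)$ over walks $P$ from $a$ to $\tau$.
- **2VPI feasibility.** Solve $m$ linear inequalities in $n$ variables, each involving at most two variables.

Inputs are rational, and costs may be negative. Time counts arithmetic operations and comparisons. The notation Õ hides powers of $\log m$, and $D=m+n\log n$.

### Previous results

To my knowledge, the best previous strongly polynomial bounds are the following.

| Problem | Previous best | This paper |
|---|---|---|
| DMDP | $O(mn^2\log m)$ deterministic [HN]; $\tilde O(mn+m^{3/4}n^{3/2})$ randomized [K] | $\tilde O(mn)$ deterministic |
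| DAPSP, equal discounts | $\tilde O(m^{3/4}n^{3/2})$ [K] | $O(mn+n^2\log n)$ deterministic |
| DAPSP, arbitrary discounts | $\tilde O(mn^2)$, see [K] | $\tilde O(mn)$ deterministic |
| 2VPI feasibility | as for DMDP | $\tilde O(mn)$ randomized |

Karczmarz's randomized bound improved the $\tilde O(mn+n^3)$ of Cohen and Megiddo [CM].

Madani, Thorup and Zwick [MTZ] solved DMDPs with *equal* discounts in $O(mn)$ time. They asked whether DAPSP with equal discounts can be solved in $\tilde O(mn)$ time. Karczmarz [K, §1] left this open, and also asked for any $o(mn^2)$ algorithm for DAPSP with arbitrary discounts. The recent almost-linear algorithm for negative-weight shortest paths [HLLZ] concerns the case $\gamma\equiv1$.

### New results

**Theorem 1.** A DMDP with arbitrary discounts can be solved deterministically in $O(nD\log^3m)$ time.

**Theorem 2.** DAPSP can be solved deterministically in $O(nD\log^3m)$ time, and in $O(nD)$ time when all discounts are equal.

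**Theorem 3.** A randomized $\tilde O(mn)$-time algorithm finds a solution of any feasible 2VPI system with high probability. It never outputs a non-solution.

All three algorithms are strongly polynomial. For sparse inputs the exponent drops from $9/4$ or $3$ to $2$. Theorem 3 has one-sided error, whereas the slower algorithm of [K] is Las Vegas.

### Method and credit

Dijkstra's algorithm fails under discounting because $c+\gamma\theta$ can be smaller than $\theta$, even if $c\ge0$. Studying randomly terminated control, Andrews and Vladimirsky [AV, §2.3–2.4] showed that an obstacle can restore causality. Their value function obeys $V\le q$, so their update $K+pq_j+(1-p)V_j$, with $K\ge0$, is at least $V_j$.

Our problems come with no such obstacle, so we construct one. For DAPSP, we use the infinite-horizon value of each strongly connected component. For DMDPs, we maintain an obstacle that works outside a set of exceptional vertices. We then run a parametric search [Me] and *guess* the answers to its expensive tests. The main point is that a wrong guess yields a better obstacle, which pays for the wasted work.

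Dijkstra's method with reduced costs was used to lower a single DMDP label by Madani [Ma] and by Dadush, Koh, Natura and Végh [DKNV, §4.3], who obtain an $O(mnD)$ algorithm. Cycle detection through parent pointers follows [AS]. Alternating Bellman–Ford and Dijkstra steps follows [DI, F]. Repairing many vertices along one long path is reminiscent of [G].

Theorem 3 does not use causality. It uses sampled hubs, as in [UY, BHK, K], and random pruning in the spirit of [C, CM].

## 2. Causality below an obstacle

In Sections 2–6, all $\gamma_e<1$. Put $M=\max_e|c_e|/(1-\gamma_e)$. Every $f_e$ maps $[-M,M]$ into itself, so all values $v_a$ and all walk costs $f_P(0)$ lie in this interval.

**Lemma 1.** Suppose $y$ satisfies $F\subseteq E$, and $q\le y$. In $O(D)$ time one can compute:

(a) the greatest $x\le q$ satisfying $F$;

(b) the least $z\ge q$ satisfying $F$, by a sequence of *raises* $z_b\leftarrow f_e^{-1}(z_a)$ along violated edges $e=ab\in F$.

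*Proof.* For $e=ab\in F$, let $\bar c_e=f_e(y_b)-y_a\ge0$. The vector $y-h$ satisfies $e$ exactly when $\gamma_eh_b\le h_a+\bar c_e$. Start from $h=y-q\ge0$.

For (a), repeatedly accept the unaccepted vertex $b$ with largest $h_b$. Repair its violated incoming edges by $h_a\leftarrow\gamma_eh_b-\bar c_e$. This value is at most $h_b$, because $h_b\ge0$.

For (b), repeatedly accept the unaccepted vertex $a$ with smallest $h_a$. Repair its violated outgoing edges by $h_b\leftarrow(h_a+\bar c_e)/\gamma_e$. This value is at least $h_a\ge0$.

In each case the accepted values form a monotone sequence, and no accepted value changes. So all edges of $F$ end up satisfied. Every repair is forced, so the result is extremal. Fibonacci heaps give the time bound. ∎

## 3. Theorem 2 from Theorem 1

For each strongly connected component $U$ containing an edge, compute the value $v^U$ of the DMDP on $G[U]$. Use Theorem 1, or the $O(mn)$ algorithm of [MTZ] if the discounts are equal. It remains to handle one target $\tau$ in $O(D)$ time.

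Write $d_a=d(a,\tau)$. Vertices that cannot reach $\tau$ have $d_a=\infty$. Process the other components in reverse topological order. For $a$ in the current component $U$, let $\rho_a$ be the minimum of $f_e(d_b)$ over edges $e=ab$ leaving $U$, and of $0$ if $a=\tau$. An empty minimum is $\infty$. A walk that leaves $U$ never returns, so

$$d_a=\inf\{f_P(\rho_b):\ b\in U,\ P\text{ a walk from }a\text{ to }b\text{ in }G[U]\}.\tag{1}$$

If $U$ contains no edge, then $d_a=\rho_a$.

Otherwise, we claim that $d\le v^U$ on $U$. Follow an optimal policy of $G[U]$ from $a$ for $N$ steps, along a walk $P$ ending at $b$. Then

$$d_a\le f_P(d_b)=v^U_a+\gamma(P)\,(d_b-v^U_b).$$

Since $d$ is finite on $U$, the last term tends to $0$ as $N\to\infty$. This proves the claim.

Apply Lemma 1(a) to $G[U]$ with $y=v^U$ and $q=\min(\rho,v^U)$, obtaining $x$. The vector $d$ satisfies the edges of $G[U]$ and is at most $q$, so $d\le x$. Conversely, $x_a\le f_P(x_b)\le f_P(\rho_b)$ for every walk in (1), so $x\le d$. The total time over all components is $O(D)$. ∎

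## 4. Solving a DMDP with few threshold queries

Call $u$ a *supersolution* if every vertex $a$ has an edge $e=ab$ with $u_a\ge f_e(u_b)$. Both $v$ and the constant vector $M$ are supersolutions.

**Lemma 2.** If $u$ is a supersolution and $z\not\le u$, then $z$ violates an edge leaving some vertex $a$ with $z_a>u_a$. In particular, $v\le u$.

*Proof.* Choose $a$ maximizing $z_a-u_a$, and $e=ab$ with $u_a\ge f_e(u_b)$. If $z$ satisfied $e$, then $0<z_a-u_a\le\gamma_e(z_b-u_b)$, contradicting maximality. ∎

For a cycle $C$ read from its vertex $a$, let $\varphi_a(C)$ be the fixed point of $f_C$. Since $v_a\le f_C(v_a)$, we have $v_a\le\varphi_a(C)$.

Consider any sequence of raises, some of which may be simultaneous. The *parent edge* of a vertex is the edge used in its last raise.

**Lemma 3.** Every parent edge $e=ab$ has $z_a\ge f_e(z_b)$. If parent edges form a cycle $C$, then $z_a>\varphi_a(C)$ for all $a$ on $C$.

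*Proof.* The last raise of $b$ made $f_e(z_b)$ equal to an earlier value of $z_a$, and labels only increase. On a cycle, the inequality is strict for the edge leaving a most recently raised vertex. Hence $z_a>f_C(z_a)$, and $\gamma(C)<1$ gives the claim. ∎

A *query* $(s,\theta)$ asks whether $\theta\le v_s$.

**Lemma 4.** A deterministic algorithm $\mathcal A$ computes $v$ using at most $Q=O(n\log m)$ queries, with $O(m\log m)$ time between queries.

*Proof.* Maintain a set $K$ of vertices with known values, initially empty. We describe a phase that takes $i$ rounds, for some $i$, and adds at least $i$ vertices to $K$. Thus there are at most $n$ rounds in total.

*The phase.* Pick $s\notin K$. Set $z_s=\theta$ and all other labels to $-\infty$, where $\theta=v_s+\varepsilon$ for a sufficiently small $\varepsilon>0$. In a round, simultaneously raise each $z_b$ to the largest $f_e^{-1}(z_a)$ over edges $e=ab$ with $a\notin K$, if this exceeds $z_b$. Stop after a round if the parent edges contain a cycle, or if $z_b>v_b$ for some $b\in K$.

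*Implementing a round.* Store finite labels as increasing affine functions of the unknown $\theta$. For each $b$, compute the upper envelope of its old label and its candidates. Collect all breakpoints and, for $b\in K$, the points where these functions equal $v_b$. Binary search locates $v_s$ among these $O(m)$ points with $O(\log m)$ queries. This determines the round and the stopping test. Ask a dummy query if none is needed.

*The phase stops.* If $b$ is raised along $ab$ in round $i>1$, then $a$ was raised in round $i-1$. So while the parent edges are acyclic, a vertex raised in round $i$ has a parent path of at least $i$ edges.

Suppose the phase has not stopped after round $n$. Then nothing was raised in that round, so all edges with tail outside $K$ are satisfied. Every vertex with $z_a>v_a$ is outside $K$, and $s$ is such a vertex. This contradicts Lemma 2 with $u=v$.

*Progress.* Let $\bar z$ denote the labels evaluated at $\theta=v_s$. Since $v$ satisfies all edges, $\bar z\le v$.

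Suppose the phase stops after round $i$. We find a vertex $b$, raised in round $i$, such that $\bar z_b=v_b$ and this value is known. If some $b\in K$ has $z_b>v_b$, take it and let $\varepsilon\to0$. Otherwise, take a vertex $b$ raised in round $i$ on the new parent cycle $C$. Lemma 3 gives $v_b\ge\bar z_b\ge\varphi_b(C)\ge v_b$, so $v_b=\varphi_b(C)$.

Follow the new parent edge of $b$ back to its tail. From there, follow the parent path as it stood after round $i-1$. That path has at least $i$ distinct vertices, all outside $K$. Inductively, each edge $e=ab'$ that we traverse has

$$v_a\ge\bar z_a\ge f_e(\bar z_{b'})=f_e(v_{b'})\ge v_a.$$

Here the starting label is from round $i$ and the others are from round $i-1$. Equality holds throughout, so we learn the values of at least $i$ new vertices. ∎

Answering each query separately by the known $O(mn)$ procedure would cost $\tilde O(mn^2)$. The next two sections reduce the amortized cost of a query to $\tilde O(m)$.

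## 5. A refuted guess improves the obstacle

We keep one global supersolution $u$, initially the constant $M$. It only decreases. Lowering $u$ preserves the supersolution property if every lowered vertex $a$ afterwards has an edge $e=ab$ with $u_a\ge f_e(u_b)$. In particular, we may:

- *relax an edge* $e=ab$, by $u_a\leftarrow\min(u_a,f_e(u_b))$;
- *relax a cycle* $C$, by $u_a\leftarrow\min(u_a,\varphi_a(C))$ for all $a$ on $C$.

A vector $\xi$ is *refuted* if $\xi\not\le u$. In that case $\xi\not\le v$.

A *base* is a pair $(S,y)$ such that $y\ge u$ and $y$ satisfies all edges with tail outside $S$. Its *size* is $|S|$. Initially $(V,M)$ is a base, and a base remains one as $u$ decreases.

**Lemma 5.** Let $(S,y)$ be a base and $W\subseteq S$. Suppose $z\le y$ satisfies all edges with tail in $(V\setminus S)\cup W$, and $z\ge u$ on $W$. Then in $O(D)$ time, possibly lowering $u$, we obtain a base $(S\setminus W,y')$.

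*Proof.* Let $q$ equal $z$ on $W$ and $y$ elsewhere. Then $u\le q\le y$ and $z\le q$. By Lemma 1(a), compute the greatest $y'\le q$ satisfying the edges with tail outside $S$. Maximality gives $z\le y'$. So for $e=ab$ with $a\in W$,

$$y'_a\le z_a\le f_e(z_b)\le f_e(y'_b).$$

Now replace $u$ by $\min(u,y')$. If this lowers $u_a$, then $y'_a<q_a$. By maximality, $y'_a=f_e(y'_b)$ for some edge $e=ab$. Thus $u$ remains a supersolution. ∎

Given a base $B=(S,y)$, to *close* $z$ means to apply Lemma 1(b) with the edges whose tails are outside $S$. The following procedure tests the guess $\xi\le v$, with an integer effort parameter $t\ge1$.

**Probe$(B,\xi,t)$.** Set $z=\xi$ and $R=S$. Perform the following *stage* once, and repeat it while $R\ne\emptyset$.

1. Erase all parent edges and close $z$. Call this round $0$.
2. In each of rounds $1,\dots,2t$, scan the edges with tail in $R$ once, raising along each violated one. Then close $z$.
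3. If the parent edges contain a cycle, relax it and *abort*.
4. Record $R$, $z$, the parent forest, and the vertices raised in round $2t$.
5. Split $R$ by the parity of the number of proper ancestors in $R$. Replace $R$ by the smaller class.

Also abort if $z\not\le u$ just before or after any closing. Since $u\le y$, Lemma 1(b) is always applicable. A probe that never aborts *passes*.

**Lemma 6.** A probe takes $O(tD\log n)$ time, and:

(a) If it aborts, we can lower $u$ within the same time bound so that $\xi$ is refuted.

(b) If it passes and $\xi$ is refuted at any later time, its record yields a base of size at most $|S|-t$ in $O(D)$ time.

(c) If it passes and $t>n$, then $\xi\le v$.

*Proof.* The set $R$ at least halves in each stage, which gives the time bound.

(a) At an abort, $z\not\le u$; in step 3 this follows from Lemma 3. Undo all raises in reverse order, relaxing the edge of each one.

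This preserves $z\not\le u$. Indeed, suppose a raise along $e=ab$ produced a label $z'_b>u_b$. The preceding label of $a$ was $f_e(z'_b)>f_e(u_b)$, which exceeds $u_a$ after the relaxation. When all raises are undone, $z=\xi$.

(b) We first prove two facts about a completed stage.

*Fact 1. The final $z$ satisfies all edges leaving $a$ if $a\notin S$, or if $a\in R$ was not raised in round $2t$.*

The first case holds because $z$ is closed. In the second, each such edge was satisfied after its last scan, and only its head could rise afterwards.

*Fact 2. The parent path of a vertex raised in round $2t$ contains at least $2t$ vertices of $R$.*

Let $\ell(b)$ be the last round of this stage in which $b$ was raised, or $0$ if there is none. Consider a parent edge $ab$ with $\ell(b)\ge1$.

- If $a\notin S$, the edge was satisfied at the end of round $\ell(b)-1$ and became violated later. So $\ell(a)\ge\ell(b)$.
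- If $a\in R$ and $\ell(b)\ge2$, the edge was satisfied just after its scan in round $\ell(b)-1$. So $\ell(a)\ge\ell(b)-1$. This is trivially true when $\ell(b)=1$.

Roots have $\ell=0$, and Fact 2 follows.

Now suppose $\xi$ is refuted. Examine the recorded stages in order. Call $a$ *high* in a stage if its recorded label exceeds the current $u_a$.

Suppose some high vertex was raised in round $2t$. Relax the edges of its parent path, from that vertex toward the root. By Lemma 3, the whole path becomes high. Its vertices in $R$ alternate between the two parity classes, so by Fact 2 at least $t$ of them belong to the next $R$. In particular, there is a next stage. These vertices are high there too, since labels only increase. Move on to that stage.

We therefore reach a stage in which no high vertex was raised in round $2t$. It is not the first stage: there $R=S$ and $z\ge\xi$, so Fact 1 would contradict Lemma 2.

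Hence its set $R$ contains a set $W$ of $t$ high vertices, none raised in round $2t$. Its labels are at most $y$, because the probe passed. By Fact 1, Lemma 5 applies to $W$. We spent $O(n)$ time per stage and made one call to Lemma 5.

(c) The argument for (b) remains valid if $u$ is lowered to the supersolution $v$. If $\xi\not\le v$, it would produce $t>n$ distinct vertices. ∎

## 6. Proof of Theorem 1

We simulate $\mathcal A$ on answers that may be wrong. If it finishes, exceeds its time bound between queries, or attempts an undefined operation, it continues forever with dummy queries $(s,-M)$. An undo log lets us roll it back at no greater cost than running it.

The state consists of the list $\sigma$ of answers given so far and a base $B=(S,y)$. Define

$$\text{progress}=|\sigma|+n-|S|.$$

The supersolution $u$ is never rolled back.

**Run$(0)$.** Let $(s,\theta)$ be the next query. Let $\xi$ equal $\max(\theta,-M)$ at $s$ and $-M$ elsewhere. Call Probe$(B,\xi,2)$. If it passes, answer "yes" and return $\xi$ with the record. Otherwise answer "no" and return the constant vector $-M$.

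**Run$(j)$, for $j\ge1$.** Let $(\sigma_0,B_0)$ be the state on entry.

1. Call Run$(j-1)$ twice in succession, obtaining $\xi^1$ and $\xi^2$. Put $\xi=\max(\xi^1,\xi^2)$.
2. Call Probe$(B_0,\xi,2^{j+1})$. If it passes, return $\xi$ with the record.
3. Otherwise, Lemma 6(a) refutes $\xi$, and hence some $\xi^i$. Apply Lemma 6(b) to the record of $\xi^i$ and adopt the resulting base. Roll $\sigma$ back to $\sigma_0$ and return the constant $-M$.

**Claim.** Every call Run$(j)$ has the following properties.

1. The final $\sigma$ extends $\sigma_0$, the base size does not increase, and progress increases by at least $2^j$.
2. Every appended "no" is correct. Every appended "yes" to a query $(s,\theta)$ has $\theta\le\xi_s$, where $\xi$ is the returned vector.
3. Either $\xi\equiv-M$, or $\xi$ comes with the record of a passed Probe$(B_0,\xi,2^{j+1})$.

*Proof.* For $j=0$, one answer is appended, and a "no" is correct by Lemma 6(a). For $j\ge1$, a return in step 2 satisfies the claim by induction.

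In step 3, the refuted $\xi^i$ is not the constant $-M$, because $u\ge v\ge-M$. So it has a record with $t=2^j$, for a base no larger than $B_0$. The new base is therefore smaller than $B_0$ by at least $2^j$, and no answers remain appended. ∎

Let $J$ be least with $2^J>Q+n$. Call Run$(J)$ with $\sigma$ empty and base $(V,M)$. On return, $|\sigma|\ge2^J-n>Q$. Property 3 and Lemma 6(c) give $\xi\le v$, so every answer in $\sigma$ is correct. Hence $\mathcal A$ has finished and has computed $v$.

Level $j$ of the recursion makes $2^{J-j}$ probes, each costing $O(2^jD\log n)$. The total is

$$O(J\,2^JD\log n)=O(nD\log^3m).$$

This dominates the $O(2^Jm\log m)$ time spent simulating $\mathcal A$.

Finally, consider the size of the numbers. The numbers in $\mathcal A$ come from composing, intersecting and taking fixed points of maps of polynomially long walks. Every other label arises from a query threshold, a cycle fixed point or $\pm M$ by polynomially many maps $f_e^{\pm1}$. The differences $h$ in Lemma 1 are needed only as heap keys. Thus all bit lengths are polynomial. ∎

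## 7. Proof of Theorem 3

Slopes are now arbitrary positive numbers. We use two published facts about a feasible system of edge constraints whose greatest solution $v$ is finite.

- **Shostak** ([S]; restated in [K, §2]). For every $a$ there are a simple path $P_a$ from $a$ to some $b$, and a simple cycle $C_a$ through $b$, with $\gamma(C_a)<1$ and $v_a=f_{P_a}(\varphi_b(C_a))$.
- **Cohen–Megiddo** ([CM]; see [K, §1.2]). Given one threshold $\theta_a$ per vertex, one can decide for all $a$ whether $\theta_a\le v_a$ in $\tilde O(mn)$ expected time, strongly polynomially.

Call the second operation a *batch*. The first fact implies that all edges of $P_a$ and $C_a$ hold with equality at $v$.

We will use only polylogarithmically many batches. The idea is to square a matrix of affine functions implicitly, computing just a few random entries of each column as functions.

### 7.1 Reduction to edge constraints

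Clear denominators. Let $M$ now be the product, over all inequalities, of one plus the sum of the absolute values of the coefficients and right-hand side. By Cramer's rule, a feasible system has a solution in $[-M,M]^n$.

Apply the standard doubling reduction [HMNT]. Introduce a variable $x_p$ for each signed original variable $p$. Write each inequality as $\alpha p+\beta q\le c$ with $\alpha,\beta>0$, allowing $p=q$. Replace it by

$$\alpha x_p-\beta x_{-q}\le c,\qquad \beta x_q-\alpha x_{-p}\le c.$$

Solutions transfer by $x_p=p$ in one direction and $p=(x_p-x_{-p})/2$ in the other.

Impose $|x_a|\le M$ by the loops $x_a\le M/2+x_a/2$ and $x_a\le M+2x_a$. We reuse $n,m$ for the size of this system, and assume for now that it is feasible. Its solution set is compact and closed under pointwise maxima, so it has a greatest element $v$.

Define

$$(Tx)_a=\min\Big(x_a,\ \min_{e=ab}f_e(x_b)\Big).$$

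It suffices to find $v_s$ for some vertex $s$ on each $C_a$. Starting from these values, with $M$ elsewhere, $n$ applications of $T$ then give $v$.

### 7.2 Hubs and operators

Let $L=\lceil\log_2n\rceil+4$, and let $\kappa=\Theta(L\log n)$ be a sufficiently large power of two. Choose nested random sets $V=H_0\supseteq\dots\supseteq H_L$, independently for each vertex, with $\Pr[a\in H_j]=\min(1,\kappa/2^j)$.

Put $w_j=\lceil2^j/L\rceil$. A fixed set of $w_j$ vertices misses $H_j$ with probability at most $e^{-\kappa/L}$. So with high probability:

**(H)** For all $a$ and $j$, any $w_j$ distinct consecutive vertices of $C_a$ include a vertex of $H_j$.

At level $j$ we will construct, for each $s\in H_j$, an interval $I_s^j=[l_s^j,r_s^j]\subseteq I_s^{j-1}$ with $l_s^j\le v_s<r_s^j$. Initially $I_s^{-1}=[-M,M+1]$. Define operators $T_j$ on $\mathbb R^{H_j}$ by

$$T_0=T,\qquad T_{j+1}x=(T_jT_j\hat x)|_{H_{j+1}},$$

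where $\hat x$ extends $x$ by $r^j$ on $H_j\setminus H_{j+1}$. By induction:

- $T_j$ is monotone, commutes with pointwise minima, and has concave coordinates;
- $T_jx\le x$, and $x\ge v$ implies $T_jx\ge v$ on $H_j$;
- $T_j$ can be evaluated in $O(2^jm)$ time.

For $a,s\in H_j$, let $g^j_{as}(\theta)=(T_jx)_a$, where $x_s=\theta$ and $x_b=r_b^{j-1}$ for $b\ne s$.

The goal of level $j$ is to make every $g^j_{as}$ equal a known affine function $\lambda^j_{as}$ on $I_s^j$. Since $T_j$ commutes with minima, this gives

$$(T_jx)_a=\min_{s\in H_j}\lambda^j_{as}(x_s)\qquad\text{for }x\in\prod_{s\in H_j}I_s^j.\tag{2}$$

**Lemma 7.** All levels can be constructed in $\tilde O(mn)$ expected time.

*Proof.* Once the intervals are found, two evaluations of $T_j$ per hub give all the $\lambda^j_{as}$. A constant number of evaluations per hub costs $O(|H_j|2^jm)$, which is $O(\kappa mn)$ in expectation.

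*Level $0$.* The function $g^0_{as}$ is the minimum of a constant, the maps of edges from $a$ to $s$, and the identity if $a=s$. There are $O(m)$ breakpoints in total. Simultaneous binary searches locate every $v_s$ among its breakpoints with $O(\log m)$ batches.

*One entry at level $j+1$.* Put $\mu=T_jr^j$ and fix $s\in H_{j+1}$. For $\theta\in I_s^j$, equation (2) shows that the inner application of $T_j$ in $g^{j+1}_{as}(\theta)$ produces the vector

$$\big(\min(\mu_b,\lambda^j_{bs}(\theta))\big)_{b\in H_j}.$$

This vector is nondecreasing in $\theta$ and at most $r^j$. At $\theta=v_s$ it is at least $v\ge l^j$.

Start the new interval as $[l,r_s^j]$, where $l$ is the least $\theta\ge l_s^j$ at which this vector is at least $l^j$. Then $l\le v_s$, and $l$ is computable in $O(n)$ time. On this interval, (2) applies again:

$$g^{j+1}_{as}(\theta)=\min_{b\in H_j}\ \min\big(\lambda^j_{ab}(\mu_b),\ \lambda^j_{ab}(\lambda^j_{bs}(\theta))\big).\tag{3}$$

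So any *one* of these functions can be computed explicitly in $O(n\log n)$ time.

*Making all entries affine.* Repeat the following for all $s\in H_{j+1}$ in parallel, until no entry is bad.

1. Evaluate $g^{j+1}_{as}$, for all $a$, at the endpoints and midpoint of the current interval of $s$. This takes three evaluations of $T_{j+1}$. By concavity, it identifies the *bad* $a$, whose functions are not affine on the interval.
2. If there is a bad $a$, choose one uniformly at random and compute (3).
3. Locate $v_s$ among its breakpoints and shrink the interval accordingly. The searches for all $s$ share $O(\log n)$ batches.

One iteration takes $\tilde O(mn)$ expected time.

To count iterations, fix $s$. Let $[\alpha_a,\beta_a]$ be the maximal affine piece of (3) with $\alpha_a\le v_s<\beta_a$. For the current interval $[l,r]$, let $X$ count the $a$ with $\alpha_a>l$, and let $Y$ count those with $\beta_a<r$. An index is bad exactly when it is counted by $X$ or $Y$.

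Choosing the index with the $i$-th smallest $\alpha_a>l$ reduces $X$ by at least $i$, and symmetrically for $Y$. So the expected decrease of $X+Y$ is at least

$$\frac{X^2+Y^2}{2(X+Y)}\ge\frac{X+Y}{4}.$$

After $i$ iterations, the probability that any hub still has a bad index is at most $2n^2(3/4)^i$. The expected number of iterations is therefore $O(\log n)$. ∎

### 7.3 Reading off the solution

The second property of $T_j$ gives $\lambda^j_{ss}(v_s)=v_s$. Whenever $\lambda^j_{ss}$ has slope less than $1$, we therefore learn $v_s$ as its unique fixed point. We show that under (H) this happens on every cycle $C=C_a$.

Let $k_0=1$ and $k_{j+1}=2k_j-w_j+1$. Since $w_j-1\le2^j/L$, we have $k_j/2^j\ge1-j/(2L)\ge1/2$ for $j\le L$.

**Claim.** If a walk $P$ along $C$ from $b\in H_j$ to $s\in H_j$ has at most $\min(k_j,|C|)$ edges, then $(T_jx)_b\le f_P(x_s)$ for all $x$.

*Proof.* This is clear for $j=0$. At level $j+1$, let $P$ have $N$ edges. It suffices to split $P$ at a vertex of $H_j$ into two parts with at most $k_j$ edges each, and apply the induction hypothesis twice.

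If $N\le k_j$, split at an endpoint. Otherwise, the admissible positions $N-k_j,\dots,k_j$ number $2k_j-N+1\ge w_j$, and (H) supplies the vertex. ∎

Take $j=\lceil\log_2|C|\rceil+1$. Then $w_j\le|C|\le k_j$, so $C$ contains some $s\in H_j$. Read $C$ from $s$. The map $f_C$ has slope less than $1$ and fixed point $v_s<r_s^j$, so the claim gives

$$\lambda^j_{ss}(r_s^j)\le f_C(r_s^j)<r_s^j.$$

Thus $\lambda^j_{ss}$ has slope less than $1$, as required.

On an arbitrary input, cut the computation off at a sufficiently large $\tilde O(mn)$ bound and check the output against the inequalities. By Markov's inequality, a feasible input succeeds with constant probability. Repeat $O(\log n)$ times, and report infeasibility if every attempt fails.

By (3), each coefficient and endpoint at level $j+1$ is a constant-size rational expression in those of level $j$. There are $O(\log n)$ levels, so bit lengths remain polynomial. This proves Theorem 3. ∎

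Whether general 2VPI feasibility has a *deterministic* $\tilde O(mn)$ algorithm remains open. Lemmas 1–3 use the assumption $\gamma_e<1$.
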